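# The optimal exponent in the thermal area law is 1/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Gibbs state of a finite-range quantum lattice Hamiltonian satisfies $I(A:B)\le C\sqrt\beta\,|\partial A|$ for all $\beta\ge1$, in every dimension and for every region $A$. We also construct nearest-neighbour chains of bounded local dimension with $I(A:B)\ge c\sqrt\beta/(\log\beta)^{9/2}$. This determines the optimal exponent of $\beta$, which was previously known only to lie between $1/3$ and $2/3$. The upper bound extends to the Rényi entropies of the thermofield double. As a consequence, one-dimensional Gibbs states on $n$ sites have matrix product approximations of polynomial bond dimension for $\beta=O(\log^2 n)$.

## 1. Introduction

Let $\Lambda$ be a finite box in $\mathbb Z^\nu$ or a $\nu$-dimensional discrete torus. Each site carries a Hilbert space of dimension at most $d$. We consider
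$$
H=\sum_{Z\subseteq\Lambda,\ \operatorname{diam}Z\le r}h_Z,\qquad \|h_Z\|\le1,\qquad \rho=\frac{e^{-\beta H}}{\operatorname{tr}e^{-\beta H}},
$$
where $h_Z$ is Hermitian and acts on $Z$, and $r\ge1$ is an integer. For $A\subseteq\Lambda$, let $B=\Lambda\setminus A$, and let $\partial A$ be the set of lattice edges between $A$ and $B$. The mutual information is $I(A:B)=S(\rho_A)+S(\rho_B)-S(\rho)$. Logarithms are natural, and $C,c$ denote positive constants depending only on $\nu,d,r$.

### The problem and previous results

Wolf, Verstraete, Hastings and Cirac [1] proved the thermal area law $I(A:B)\le C\beta|\partial A|$. Kuwahara, Alhambra and Anshu [2] asked for the infimum $\gamma_c$ of the exponents $\gamma$ for which a bound $I(A:B)\le C\beta^\gamma|\partial A|$ holds for all such systems at low temperature. The best previous results are as follows.

- **Upper bound.** For planar cuts, [2] proves $I(A:B)\le C\beta^{2/3}|\partial A|(\log^{2/3}|\partial A|+\log\beta)$.
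- **Lower bound.** The bound $\gamma_c\ge1/5$ was derived in [2] from the Gottesman–Hastings chain [3]. Anshu, Balasubramanian, Haferkamp, Harrow and Tan [4] recently improved it to $\gamma_c\ge1/3$. They also record the conjecture $\gamma_c=1/2$.
- **Rényi entropies.** Kuwahara [5] constructed chains whose Rényi entanglement of purification is $\Omega(\beta^{2/3})$ at order $\alpha\asymp\beta^{-1/3}$. He leaves the question for mutual information open.

### Results

For a bipartite unit vector $\psi$ with squared Schmidt coefficients $\lambda_1\ge\lambda_2\ge\cdots$, put
$$
S_\alpha(\psi)=\frac1{1-\alpha}\log\sum_i\lambda_i^\alpha .
$$
This is nonincreasing in $\alpha$, and $S_1$ is defined by continuity.

The *thermofield double* is $\rho^{1/2}$, regarded as a unit vector in the tensor product of the operator spaces of $A$ and $B$, with the Hilbert–Schmidt inner product. We write $S_\alpha(A)$ for its Rényi entanglement entropy.

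**Theorem 1.** For all $A\subseteq\Lambda$, $\beta\ge1$ and $0<\alpha\le1$,
$$
S_\alpha(A)\le C\Big(\sqrt{\beta/\alpha}+1/\alpha\Big)|\partial A|. \tag{1}
$$
Moreover, there are states $\sigma_A,\sigma_B$ with $\rho\le e^{C\sqrt\beta|\partial A|}\,\sigma_A\otimes\sigma_B$. In particular,
$$
I(A:B)\le C\sqrt\beta\,|\partial A| .
$$

At $\alpha\asymp\beta^{-1/3}$, the bound (1) matches the lower bound of [5] up to a constant factor.

Let $E_R(\rho)$ be the relative entropy of entanglement, that is, the minimum of $D(\rho\|\sigma)$ over separable states $\sigma$.

**Theorem 2.** There are absolute constants $d_0,\beta_0,c>0$ such that, for every $\beta\ge\beta_0$, some nearest-neighbour chain with local dimension at most $d_0$ and terms of norm at most $1$ satisfies
$$
I(A:B)\ \ge\ E_R(\rho)\ \ge\ c\,\frac{\sqrt\beta}{(\log\beta)^{9/2}},
$$
where $A$ is the left half of the chain.

Parallel uncoupled copies of this chain give the same lower bound on $I(A:B)/|\partial A|$ in every dimension. Hence **$\gamma_c=1/2$ in every dimension, and the infimum is attained.** As in [2, 4], the chain in Theorem 2 depends on $\beta$. We do not know whether its logarithmic factor can be removed.

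**Corollary 3.** Consider an open chain of $n$ sites. Let $\beta\ge1$, $0<\varepsilon<1$ and $L=\log(n/\varepsilon)$. There is a matrix product operator $Y$ of bond dimension $\chi$ with $\|\rho-YY^\dagger\|_1\le3\varepsilon$ and
$$
\log\chi\le C\big(\sqrt\beta+(\beta L)^{1/3}+\sqrt L\big).
$$

The corresponding bound in [2] is $\tilde O(\beta^{2/3}+\sqrt{\beta L})$.

### Method

Our starting point is the idea that Gelß, Matera, Schneider and Uschmajew [6], following Arad, Kitaev, Landau and Vazirani [7], use for linear equations and ODEs. In a tensor train, a nearest-neighbour term increases only one bond rank. The cost of applying many terms is therefore shared among $s$ neighbouring bonds, and moving the cut among these bonds costs only the dimension of the sites in between. They combine this observation with polynomial approximation.

We apply the same sharing argument to the *norms* of the tensor train cores instead of their ranks (Section 2). This avoids logarithmic losses. We then replace polynomial approximation by a harmonic measure estimate of Hirschman type [8, 9] (Section 3). That estimate bounds the entropy by half of itself plus the desired quantity, a bootstrap in the spirit of [7, 10].

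The lower bound (Section 5) is independent of these arguments. It simulates the antiferromagnetic $SU(N)$ exchange chain on $N$ sites using many Feynman–Kitaev clocks, with sweeping heads as in [11].

**Notation.** We write $\|\cdot\|$ for the operator norm or the Euclidean norm, and $\|\cdot\|_p$ for the Schatten (quasi-)norm. The coefficient matrix of a bipartite vector $\psi$ is $\hat\psi$. Its singular values are the Schmidt coefficients of $\psi$.

## 2. Tensor trains and real-time evolution

A *layered system* consists of a finite-dimensional space $\mathcal H_0\otimes\cdots\otimes\mathcal H_s$ and a Hamiltonian
$$
H=\sum_{j=0}^sH_j+\sum_{j=1}^sV_j .
$$
Here $H_j$ is Hermitian on $\mathcal H_j$, and $V_j$ is Hermitian on $\mathcal H_{j-1}\otimes\mathcal H_j$. For an operator on two layers, let
$$
\|V\|_\pi=\inf\Big\{\sum_k\|a_k\|\|b_k\|:\ V=\sum_ka_k\otimes b_k\Big\}.
$$
This norm is submultiplicative, and $\|1\|_\pi=1$. Define
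$$
w=\log\dim(\mathcal H_1\otimes\cdots\otimes\mathcal H_{s-1}),\qquad J=\frac1s\sum_{j=1}^s\|V_j\|_\pi .
$$
There is no restriction on $\dim\mathcal H_0$, $\dim\mathcal H_s$ or $\|H_j\|$. In Sections 2 and 3, the cut separates $\mathcal H_0$ from all the other layers.

**Proposition 4.** If the unit vector $\phi$ is a product across the cut, then for all real $t$,
$$
S_{1/(s+1)}(e^{-itH}\phi)\le2w+2J|t| .
$$

The case $s=1$ is the Rényi-$\frac12$ bound of Kim et al. [12]. What we need is that the coefficient of $|t|$ does not grow as the Rényi order decreases.

*Proof.* Let $d_j=\dim\mathcal H_j$, and fix orthonormal bases. A tensor train representation of a vector $\psi$ is an identity
$$
\psi(i_0,\dots,i_s)=G_0(i_0)G_1(i_1)\cdots G_s(i_s),
$$
where the $G_j(i)$ are $\chi_j\times\chi_{j+1}$ matrices and $\chi_0=\chi_{s+1}=1$. Put $|G_j|^2=\sum_i\|G_j(i)\|_2^2$, and define
$$
\mathcal N(\psi)=\inf\prod_{j=0}^s|G_j| .
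$$
The infimum is over all representations, with arbitrary ranks $\chi_j$. Let $p=2/(s+1)$. We prove three properties of $\mathcal N$.

**(a) For every $\psi$, we have $\|\hat\psi\|_p\le e^{sw/2}\mathcal N(\psi)$.**

Let $M_0$ be the matrix with rows $G_0(i)$. For $j\ge1$, let $M_j=[G_j(1)\ \cdots\ G_j(d_j)]$. Then $\|M_j\|_2=|G_j|$ and
$$
\hat\psi=M_0\,M_1\,(1_{d_1}\otimes M_2)\cdots(1_{d_1\cdots d_{s-1}}\otimes M_s).
$$
Each identity factor has dimension at most $e^w$. Now apply Hölder's inequality
$$
\|X_0\cdots X_s\|_{2/(s+1)}\le\prod_j\|X_j\|_2 .
$$
This inequality is valid for exponents below $1$ as well. It follows from Horn's product inequalities for singular values and the scalar Hölder inequality [13, §3.3].

**(b) We have $\mathcal N(\phi)\le e^{sw/2}$.**

Write $\phi=u\otimes v$ with unit vectors $u,v$. Take $G_0(i)=u(i)$. For $1\le j<s$, take $G_j(i)=1_{d_1\cdots d_{j-1}}\otimes e_i^{T}$, so that the bond records the indices $i_1,\dots,i_j$. Let $G_s(i)$ be the column vector $v(\cdot,i)$. Then $|G_0|=|G_s|=1$, and the other cores satisfy $|G_j|^2=d_1\cdots d_j\le e^w$.

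**(c) A unitary on one layer preserves $\mathcal N$. If $V$ acts on layers $j-1$ and $j$, then $\mathcal N(V\psi)\le\|V\|_\pi\,\mathcal N(\psi)$.**

The first statement is immediate. For the second, stack the matrices $G_{j-1}(i)$ vertically to form $P$, and place the matrices $G_j(i)$ side by side to form $Q$. The vector $\psi$ depends on these two cores only through $PQ$, and it does so linearly.

Applying $a\otimes b$ replaces $PQ$ by $(a\otimes1)PQ(b^T\otimes1)$. Hence applying $V$ replaces $PQ$ by a matrix $\Theta$ with
$$
\|\Theta\|_1\le\|V\|_\pi\|PQ\|_1\le\|V\|_\pi\,|G_{j-1}|\,|G_j| .
$$
The singular value decomposition gives $\Theta=P'Q'$ with $\|P'\|_2\|Q'\|_2=\|\Theta\|_1$. Use $P'$ and $Q'$ as the new cores, and keep all the others. This proves (c).

Now approximate $e^{-itH}$ by the Lie–Trotter product of the exponentials of the $H_j$ and $V_j$. We have $\|e^{-i\delta V_j}\|_\pi\le e^{|\delta|\|V_j\|_\pi}$. By (a), (b) and (c), every Trotter approximant $\psi$ to $e^{-itH}\phi$ therefore satisfies
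$$
\|\hat\psi\|_p\le e^{sw+sJ|t|}.
$$
By continuity, so does the limit. Finally, $S_{1/(s+1)}(\psi)=\frac2s\log\|\hat\psi\|_p$. ∎

## 3. From real time to the Gibbs state

**Lemma 5.** For every bipartite state $\rho$ there are states $\sigma_A,\sigma_B$ with
$$
\rho\le e^{2S_{1/3}(\rho^{1/2})}\,\sigma_A\otimes\sigma_B .
$$

*Proof.* Take a Schmidt decomposition $\rho^{1/2}=\sum_i\sqrt{\lambda_i}\,a_i\otimes b_i$, with $\|a_i\|_2=\|b_i\|_2=1$. Put $\zeta=\sum_i\lambda_i^{1/3}$, and define the states
$$
\sigma_A=\zeta^{-1}\sum_i\lambda_i^{1/3}a_i^\dagger a_i,\qquad \sigma_B=\zeta^{-1}\sum_i\lambda_i^{1/3}b_i^\dagger b_i .
$$
By Cauchy–Schwarz, $\|\rho^{1/2}v\|^2\le\zeta\sum_i\lambda_i^{2/3}\|(a_i\otimes b_i)v\|^2$ for every vector $v$. Therefore
$$
\rho\le\zeta\sum_i\lambda_i^{2/3}\,a_i^\dagger a_i\otimes b_i^\dagger b_i\le\zeta^3\,\sigma_A\otimes\sigma_B .
$$
The second inequality adds the positive semidefinite terms with unequal indices. Finally, $3\log\zeta=2S_{1/3}(\rho^{1/2})$. ∎

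**Proposition 6.** Let $\rho$ be the Gibbs state of a layered system at inverse temperature $\beta$. If $0<\alpha\le1/3$ and $s\ge4/\alpha$, then
$$
S_\alpha(\rho^{1/2})\le4w+\frac{3\beta J}{\alpha s}.
$$

*Proof.* Write $S=S_\alpha(\rho^{1/2})$, which is finite. Put $m=1/\alpha-1$, so that $2\le m\le s/4$.

By Lemma 5 and monotonicity in $\alpha$, there is a product state $\sigma=\sigma_A\otimes\sigma_B$ with $\rho\le e^{2S}\sigma$. Since $\rho$ is invertible, so is $\sigma$. Consider the entire function
$$
X(z)=\rho^z\sigma^{1/2-z},\qquad X(1/2)=\rho^{1/2}.
$$
Regard $X(z)$ as a bipartite vector, and let $\lambda_1(z)\ge\lambda_2(z)\ge\cdots$ be its squared Schmidt coefficients. Define
$$
q_i=\frac{\lambda_i(1/2)^\alpha}{\sum_k\lambda_k(1/2)^\alpha},\qquad
\eta=-\sum_iq_i\log q_i,\qquad
u(z)=\sum_iq_i\log\frac{\lambda_i(z)}{q_i}.
$$
Terms with $q_i=0$ are omitted.

**Step 1: $u$ is subharmonic.** We have $\lambda_1(z)\cdots\lambda_k(z)=\|\wedge^k\hat X(z)\|^2$. Summation by parts gives
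$$
u(z)=\eta+2\sum_k(q_k-q_{k+1})\log\|\wedge^k\hat X(z)\| .
$$
The coefficients $q_k-q_{k+1}$ are nonnegative, and the logarithm of the norm of a holomorphic matrix function is subharmonic. So $u$ is subharmonic.

Also, $u$ is bounded above on the strip $0\le\operatorname{Re}z\le1$, because $\|X(z)\|_2$ depends only on $\operatorname{Re}z$. The Poisson inequality for the strip gives
$$
u(1/2)\le\int_{\mathbb R}\big(u(iy)+u(1+iy)\big)\,\omega(y)\,dy,\qquad \omega(y)=\frac1{2\cosh\pi y}. \tag{2}
$$
Here $\int\omega=1/2$. To allow the value $-\infty$, apply the inequality to the bounded continuous subharmonic function $\max(u,-R)$ and let $R\to\infty$.

**Step 2: values of $u$.** For $0<\gamma\le1$, Jensen's inequality gives
$$
\gamma u(z)+(1-\gamma)\eta=\sum_iq_i\log\frac{\lambda_i(z)^\gamma}{q_i}\le\log\sum_i\lambda_i(z)^\gamma. \tag{3}
$$
Equality holds for $z=1/2$ and $\gamma=\alpha$. Thus
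$$
u(1/2)=m(S-\eta). \tag{4}
$$

On the right boundary of the strip,
$$
\|X(1+iy)\|_2=\|\rho\,\sigma^{-1/2}\|_2\le\|\rho^{1/2}\|_2\,\|\rho^{1/2}\sigma^{-1/2}\|\le e^{S}.
$$
So (3) with $\gamma=1$ gives
$$
u(1+iy)\le2S. \tag{5}
$$

On the left boundary, $X(iy)$ equals, up to a phase,
$$
e^{-i\beta yH}\big(\sigma_A^{1/2-iy}\otimes\sigma_B^{1/2-iy}\big).
$$
This is a unit product vector evolved for the real time $\beta y$. The Hamiltonian acts only on the row indices of the operator. Attach the column index of $A$ to layer $0$ and the column index of $B$ to layer $s$. This changes neither $w$ nor $J$, so Proposition 4 applies. Using (3) with $\gamma=1$ and with $\gamma=1/(s+1)$, we obtain
$$
u(iy)\le0\qquad\text{and}\qquad u(iy)\le s\,(2w+2\beta J|y|-\eta). \tag{6}
$$

**Step 3: cancelling $\eta$.** Choose $y_0>0$ such that
$$
\int_{-y_0}^{y_0}\omega(y)\,dy=\frac1\pi\arctan\sinh(\pi y_0)=\frac ms .
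$$
Since $m/s\le1/4$, we have $\cosh\pi y\le\sqrt2$ on this interval. Hence $y_0\le\sqrt2\,m/s$. Since $\omega$ decreases with $|y|$,
$$
\int_{-y_0}^{y_0}|y|\,\omega(y)\,dy\le\frac{y_0}2\cdot\frac ms .
$$
Insert (4) and (5) into (2). Use the second bound of (6) for $|y|\le y_0$, and the first bound elsewhere. The result is
$$
m(S-\eta)\le S+m\,(2w+\beta Jy_0-\eta).
$$
The terms containing $\eta$ cancel. Since $m\ge2$, it follows that
$$
S\le \frac S2+2w+\sqrt2\,\beta J\,\frac ms .
$$
The proposition follows because $m\le1/\alpha$ and $2\sqrt2<3$. ∎

## 4. Proofs of Theorem 1 and Corollary 3

To handle an arbitrary region, we first smooth its indicator function.

**Lemma 7.** For every $A\subseteq\Lambda$ and integer $\ell\ge1$, there is a function $f:\Lambda\to[0,1]$ such that $|f(x)-f(y)|\le1/\ell$ for neighbouring sites, and
$$
\sum_x|f(x)-1_A(x)|\le2^\nu\ell\,|\partial A| .
$$

*Proof.* If $\Lambda$ is a box, extend $1_A$ by reflections to the torus with doubled side lengths. In either case we have a function on a torus satisfying
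$$
\sum_{i=1}^\nu\sum_x|1_A(x+e_i)-1_A(x)|\le2^\nu|\partial A| .
$$
Let $f(x)$ be the average of $1_A(x+v)$ over $v\in\{0,\dots,\ell-1\}^\nu$. A unit shift of $x$ replaces a fraction $1/\ell$ of the terms in this average, which gives the first claim.

Telescoping along coordinate directions gives $\sum_x|1_A(x+v)-1_A(x)|\le2^\nu\ell|\partial A|$ for each $v$. Averaging over $v$ and restricting to $\Lambda$ gives the second claim. ∎

*Proof of Theorem 1.* By monotonicity, it suffices to prove (1) for $\alpha\le1/3$. Set
$$
s=\Big\lceil\sqrt{\beta/\alpha}+4/\alpha\Big\rceil ,
$$
and take $f$ from Lemma 7 with $\ell=3rs$. Define
$$
g(x)=\min\big\{s,\max\{0,\lceil s(2-3f(x))\rceil\}\big\},\qquad \Lambda_j=g^{-1}(j).
$$
If two sites are within distance $r$, their values of $g$ differ by at most $1$. So $H$ is a layered system with layers $\Lambda_0,\dots,\Lambda_s$. An empty layer has dimension $1$.

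Let $W=\{x:|f(x)-1_A(x)|\ge1/3\}$. By Lemma 7, $|W|\le Cs|\partial A|$. Outside $W$, we have $g=0$ on $A$ and $g=s$ on $B$. Thus $W$ contains the inner layers $\Lambda_1,\dots,\Lambda_{s-1}$ and the symmetric difference $A\triangle\Lambda_0$.

Every term that meets two layers meets an inner layer, and hence meets $W$. There are at most $C|W|$ such terms. Expansion in matrix units shows that each has $\|h_Z\|_\pi\le d^{2|Z|}\le C$. Hence $w\le Cs|\partial A|$ and $J\le C|\partial A|$. Proposition 6 gives
$$
S_\alpha(\Lambda_0)\le C\Big(s+\frac\beta{\alpha s}\Big)|\partial A| .
$$

It remains to move the cut from $\Lambda_0$ to $A$. We use weak subadditivity [14]. For any state $\tau_{UV}$, the state $\tau_U\otimes1/\dim V$ is an average of unitary conjugates of $\tau_{UV}$. By concavity,
$$
\operatorname{tr}\tau_{UV}^\alpha\le(\dim V)^{1-\alpha}\operatorname{tr}\tau_U^\alpha .
$$
The two sides of a pure state have equal entropy. So moving a subsystem $V$ across the cut, in either direction, raises $S_\alpha$ by at most $\log\dim V$.

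Each site of the thermofield double has dimension at most $d^2$. Therefore $S_\alpha(A)\le S_\alpha(\Lambda_0)+2|W|\log d$, which proves (1).

Lemma 5 and (1) with $\alpha=1/3$ give $\rho\le e^{C\sqrt\beta|\partial A|}\sigma_A\otimes\sigma_B$. By operator monotonicity of the logarithm,
$$
I(A:B)\le D(\rho\,\|\,\sigma_A\otimes\sigma_B)\le C\sqrt\beta\,|\partial A| . \qquad∎
$$

*Proof of Corollary 3.* Let $\alpha\le1/2$. At any cut of the chain, the squared Schmidt coefficients of $\rho^{1/2}$ satisfy
$$
\sum_{i>\chi}\lambda_i\le\lambda_\chi^{1-\alpha}\sum_i\lambda_i^\alpha\le\big(e^{S_\alpha}/\chi\big)^{(1-\alpha)/\alpha}.
$$
This is at most $\varepsilon^2/n$ once $\log\chi\ge S_\alpha+4\alpha L$.

By the tensor train truncation theorem [15, Theorem 2.2], there is a tensor train $Y$ of ranks at most $\chi$ whose squared error is at most the sum of these tails over all cuts. Thus $\|\rho^{1/2}-Y\|_2\le\varepsilon$, and so $\|\rho-YY^\dagger\|_1\le\varepsilon(2+\varepsilon)\le3\varepsilon$.

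By (1), we can take $\log\chi\le C(\sqrt{\beta/\alpha}+1/\alpha+\alpha L)$. The choice
$$
\alpha=\min\Big\{\tfrac12,\ \max\big\{(\beta/L^2)^{1/3},L^{-1/2}\big\}\Big\}
$$
gives the claim. ∎

## 5. Proof of Theorem 2

Let $N=2^k$ with $k$ large. We construct a chain of $Nk$ sites in which every state of energy at most $c/(Nk^8)$ above the ground energy has $E_R\ge N/5$.

### 5.1 Almost antisymmetric states are highly entangled

On $(\mathbb C^N)^{\otimes N}$, let $F_{ij}$ swap the factors $i$ and $j$, and put $F_j=F_{j,j+1}$.

**Lemma 8.** For large even $N$, there is an orthogonal projector $\Pi$ on $(\mathbb C^N)^{\otimes N}$ with the following properties.

1. For every vector $v$,
$$\|(1-\Pi)v\|^2\le200N\sum_{j=1}^{N-1}\|(1+F_j)v\|^2 .$$
2. If $v_1$ and $v_2$ are unit vectors on the first and last $N/2$ factors, then $\|\Pi(v_1\otimes v_2)\|^2\le e^{-N/2}$.

*Proof.* We use two standard facts about the irreducible representation of the symmetric group $\mathfrak S_N$ with Young diagram $\mu$, row lengths $\mu_i$ and column lengths $\mu_i'$ [16].

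- The sum of all transpositions acts as the scalar $\sum_i\binom{\mu_i}2-\sum_i\binom{\mu_i'}2$.
- The dimension $f_\mu$ is the number of standard tableaux of shape $\mu$. If $\mu_1'=N-b$, the multiplicity $g_\mu$ of the sign representation of $\mathfrak S_{N-b}$ is the number of standard fillings of $\mu$ with its first column removed.

Let $\Pi_b$ project onto the isotypic components with $\mu_1'=N-b$. Set $\Pi=\sum_{b\le N/100}\Pi_b$.

*Property 1.* On the range of $\Pi_b$,
$$
\sum_{i<j}(1+F_{ij})\ge\binom N2-\sum_i\binom{\mu_i'}2\ge\binom N2-\frac{N(\mu_1'-1)}2=\frac{Nb}2 .
$$
Since $(1+F_{ij})^2=2(1+F_{ij})$, it follows that
$$
\sum_{i<j}\|(1+F_{ij})v\|^2\ge\frac{N^2}{100}\|(1-\Pi)v\|^2 .
$$
We now use the usual comparison with adjacent transpositions [17]. The unitary $-F_{ij}$ is a product of the unitaries $-F_l$, each used at most twice. Telescoping and Cauchy–Schwarz give
$$
\|(1+F_{ij})v\|^2\le4N\sum_l\|(1+F_l)v\|^2 .
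$$
Summing over the fewer than $N^2/2$ pairs proves property 1.

*Property 2.* For $\Sigma\subseteq\{1,\dots,N\}$, let $P_\Sigma$ be the antisymmetrizing projector on the factors in $\Sigma$. The sum $\sum_{|\Sigma|=N-b}P_\Sigma$ is positive semidefinite and comes from a central element of the group algebra. Taking traces shows that it acts as $\binom Nb g_\mu/f_\mu$ on a component with $\mu_1'=N-b$.

A standard tableau is determined by the set of entries outside its first column together with their relative arrangement. Hence $f_\mu\le\binom Nb g_\mu$, and therefore
$$
\Pi_b\le\sum_{|\Sigma|=N-b}P_\Sigma .
$$

Split such a set $\Sigma$ into its parts $\Sigma_1,\Sigma_2$ in the two halves. Then $N/2-b\le|\Sigma_1|\le N/2$. Regard $P_\Sigma$ as an operator on the factors in $\Sigma$, where it has trace $\binom Nb$.

Its partial trace over $\Sigma_2$ is $U(N)$-invariant and supported on the irreducible space $\wedge^{|\Sigma_1|}\mathbb C^N$. So this partial trace has norm $\binom Nb/\binom N{|\Sigma_1|}$. Let $\tau_i$ be the marginal of $v_i$ on $\Sigma_i$. Then
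$$
\operatorname{tr}\big[P_\Sigma(\tau_1\otimes\tau_2)\big]\le\operatorname{tr}\big[P_\Sigma(\tau_1\otimes1)\big]\le\binom Nb\Big/\binom N{N/2-b}.
$$
With $h$ denoting binary entropy, we conclude that
$$
\|\Pi(v_1\otimes v_2)\|^2\le\sum_{b\le N/100}\frac{\binom Nb^2}{\binom N{N/2-b}}\le(N+1)^2e^{-N(h(0.49)-2h(0.01))}.
$$
Since $h(0.49)-2h(0.01)>0.58$, property 2 holds for large $N$. ∎

### 5.2 A chain of bounded local dimension

Take $N$ consecutive blocks of $k$ sites, with one *data qubit* at each site. Identify the data space of each block with $\mathbb C^N$, reading the bits from left to right in odd blocks and from right to left in even blocks. Put $K=2k$. With this convention, reversing the order of the $K$ data qubits in blocks $j$ and $j+1$ is exactly $F_j$.

For $1\le j<N$, *clock $j$* has one cell at each of the $K$ sites of blocks $j$ and $j+1$. A cell has the six basis states $0,\mathsf L,\mathsf R,\triangleleft,\triangleright,\mathsf E$. Each site carries at most two cells, so its dimension is at most $72$.

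**Constraints.** A configuration of all the clocks is *legal* if it satisfies the following local constraints.

- No site has two nonzero cells.
- In each clock, the first letter is not $\mathsf R$ and the last letter is not $\mathsf L$.
- In each clock, every pair of adjacent letters is one of
$$
\mathsf{LL},\ \ \mathsf L{\triangleleft},\ \ \mathsf L{\triangleright},\ \ \mathsf{LE},\ \ {\triangleleft}\mathsf R,\ \ {\triangleright}\mathsf R,\ \ \mathsf{RR},\ \ {\triangleleft}0,\ \ {\triangleright}0,\ \ \mathsf R0,\ \ \mathsf E0,\ \ 00 .
$$

The last two conditions say precisely that each clock holds a word of length $K$ of one of the forms
$$
0^K,\qquad \mathsf L^*{\triangleleft}\,\mathsf R^*0^*,\qquad \mathsf L^*{\triangleright}\,\mathsf R^*0^*,\qquad \mathsf L^*\mathsf E\,0^* .
$$
There are $M=1+K(K+1)+K=(K+1)^2$ such words.

**Rules.** Each clock has the following rewriting rules.

| Rule | Rewriting | Position | Action on the data |
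|---|---|---|---|
| 1 | $0\to\triangleleft$ | first cell | none |
| 2 | $\triangleleft\to\triangleright$ | first cell | none |
| 3 | ${\triangleright}\mathsf R\to\mathsf L{\triangleright}$ | any | none |
| 4 | ${\triangleright}0\to\mathsf L{\triangleleft}$ | any | none |
| 5 | $\mathsf L{\triangleleft}\to{\triangleleft}\mathsf R$ | any | swap the two qubits |
| 6 | $\triangleright\to\mathsf E$ | last cell | multiply by $-1$ |
| 7 | $\mathsf{LE}\to\mathsf E0$ | any | none |
| 8 | $\mathsf E\to0$ | first cell | none |

Exactly one rule applies to each of the $M$ words, and the rules arrange these words in a single cycle. Starting from $0^K$, the clock performs rounds $i=1,\dots,K$. In round $i$, the head $\triangleleft$ appears at cell $i$ and carries the data qubit there to cell $1$. It then returns to cell $i$ as $\triangleright$.

After round $i$, the first $i$ qubits have been reversed. After round $K$, rules 6–8 erase the clock.

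Deleting the edge given by rule 6 turns the cycle into a path. Number its words in order by $t=-K,\dots,T$, where $T=K(K+1)$. Thus word $-K$ is $\mathsf L^{K-1}\mathsf E$, word $0$ is $0^K$, and word $T$ is $\mathsf L^{K-1}{\triangleright}$. We will use the following property:

(∗) Moving along this path towards $t=0$ never enlarges the set of nonzero cells. Such a move therefore preserves legality.

For $t>0$, let $U_j(t)$ be the product of the swaps performed by clock $j$ from word $0$ to word $t$. For $t\le0$, let $U_j(t)=1$. Then $U_j(T)=F_j$, and $U_j(t)$ acts only on sites where word $t$ is nonzero. So for a legal configuration $\mathbf t=(t_1,\dots,t_{N-1})$, the factors of
$$
U(\mathbf t)=\prod_jU_j(t_j)
$$
have disjoint supports.

**Hamiltonian.** For each clock, rule and position, define a partial isometry $\Gamma$. It applies the rule, together with its action on the data, provided that all constraints involving the rewritten cells hold both before and after. It annihilates all other basis states. Its initial and final spaces are orthogonal. Let
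$$
H=H_{\rm pen}+\sum_\Gamma\big(\Gamma^\dagger\Gamma+\Gamma\Gamma^\dagger-\Gamma-\Gamma^\dagger\big),
$$
where $H_{\rm pen}$ counts the violated constraints.

Every term is positive semidefinite, has norm at most $2$, and acts on at most four consecutive sites. Each site meets a bounded number of terms. The operators $\Gamma$ and $\Gamma^\dagger$ preserve the set of violated constraints. Hence the span of the legal configurations is invariant under $H$, and $H\ge1$ on its orthogonal complement.

Write a vector in the legal subspace as
$$
\psi=\sum_{\mathbf t\text{ legal}}|\mathbf t\rangle\otimes U(\mathbf t)f(\mathbf t),\qquad f(\mathbf t)\in(\mathbb C^N)^{\otimes N}.
$$
Then $\langle\psi,H\psi\rangle=\sum_j\mathcal E_j$, where $\mathcal E_j$ is a sum over the moves $\mathbf t\to\mathbf t'$ of clock $j$ between legal configurations. Each move contributes
$$
\begin{cases}\|f(\mathbf t')+F_jf(\mathbf t)\|^2&\text{for rule 6},\\ \|f(\mathbf t')-f(\mathbf t)\|^2&\text{for the other rules}.\end{cases} \tag{7}
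$$
Indeed, for rule 6 we have $U(\mathbf t)=U(\mathbf t')F_j$. For every other rule, $U(\mathbf t')$ is $U(\mathbf t)$ followed by the data action of that rule.

If $f$ is constant and equal to the totally antisymmetric vector, every contribution in (7) vanishes. So the ground energy of $H$ is $0$.

**Lemma 9.** For every $\psi$ in the legal subspace,
$$
\sum_{j=1}^{N-1}\sum_{\mathbf t}\|(1+F_j)f(\mathbf t)\|^2\le60M^4\langle\psi,H\psi\rangle .
$$

*Proof.* Fix $j$, and ignore any clock whose index is out of range. Partition the legal configurations into classes according to the values of all clocks other than $j-1,j,j+1$. Each class has at most $M^3$ elements.

Fix a class. Let $\mathcal E$ be the part of $\mathcal E_{j-1}+\mathcal E_j+\mathcal E_{j+1}$ that comes from moves within it. Let $\mathbf t^0$ be the member of the class in which these three clocks are $0$.

By (∗), each $\mathbf t$ in the class is joined to $\mathbf t^0$ by at most $3M$ distinct moves between legal configurations, none using rule 6. By (7) and Cauchy–Schwarz,
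$$
\|f(\mathbf t)-f(\mathbf t^0)\|\le\sqrt{3M\mathcal E}.
$$

Clock $j$ shares sites only with clocks $j\pm1$. So, starting from $\mathbf t^0$, it can run through its entire cycle. Let $f_t$ be the value of $f$ when it is at word $t$, so that $f_0=f(\mathbf t^0)$. We have
$$
(1+F_j)f_0=(f_0-f_{-K})+(f_{-K}+F_jf_T)+F_j(f_0-f_T).
$$
Telescoping over the $M$ moves of the cycle gives $\|(1+F_j)f_0\|\le\sqrt{M\mathcal E}$. Therefore
$$
\|(1+F_j)f(\mathbf t)\|^2\le(1+2\sqrt3)^2M\mathcal E\le20M\mathcal E .
$$
Sum over $\mathbf t$ in the class, then over classes, and finally over $j$. Each $\mathcal E_i$ is counted at most three times. ∎

### 5.3 The Gibbs state

Define the projector
$$
\tilde\Pi=\sum_{\mathbf t\text{ legal}}|\mathbf t\rangle\langle\mathbf t|\otimes U(\mathbf t)\,\Pi\,U(\mathbf t)^\dagger .
$$
We show that it distinguishes the Gibbs state from every state that is separable across the middle of the chain.

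**The Gibbs state passes the test.** We have
$$
1-\tilde\Pi\le12000\,NM^4H .
$$
On the legal subspace, this follows from Lemma 8(1) and Lemma 9. On its complement, it follows from $H\ge1$.

Since the ground energy is $0$, we have $\operatorname{tr}e^{-\beta H}\ge1$. Hence
$$
\beta\operatorname{tr}(\rho H)=S(\rho)-\log\operatorname{tr}e^{-\beta H}\le Nk\log72 .
$$
As $M=(2k+1)^2$, there is an absolute constant $C_0$ such that
$$
\beta\ge C_0N^2k^9\quad\Longrightarrow\quad\operatorname{tr}(\rho\tilde\Pi)\ge\tfrac12. \tag{8}
$$

**Separable states fail the test.** Consider a pure product state across the middle cut. Conditioning on a basis configuration $\mathbf t$ of the clock cells leaves the data in a product state $v_1\otimes v_2$.

Only the factor $U_{N/2}(t_{N/2})$ of $U(\mathbf t)$ crosses the cut. It acts on at most $k$ qubits on each side, so its operator Schmidt rank is at most $N^2$. The Schmidt coefficients of the unit vector $U(\mathbf t)^\dagger(v_1\otimes v_2)$ therefore sum to at most $N$. By Lemma 8(2) and the triangle inequality,
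$$
\|\Pi\,U(\mathbf t)^\dagger(v_1\otimes v_2)\|\le Ne^{-N/4}.
$$
Squaring and averaging gives, for every separable state $\sigma$,
$$
\operatorname{tr}(\sigma\tilde\Pi)\le N^2e^{-N/2}. \tag{9}
$$

**Conclusion.** Apply monotonicity of relative entropy to the measurement $\{\tilde\Pi,1-\tilde\Pi\}$. If $N$ is large and $\beta\ge C_0N^2k^9$, then (8) and (9) give
$$
D(\rho\|\sigma)\ge\tfrac12\Big(\frac N2-2\log N\Big)-\log2\ge\frac N5
$$
for every separable $\sigma$. Since $\rho_A\otimes\rho_B$ is separable, $I(A:B)\ge E_R(\rho)\ge N/5$.

Given a large $\beta$, choose the largest $k$ with $C_04^kk^9\le\beta$. Then
$$
N=2^k\ge c\,\frac{\sqrt\beta}{(\log\beta)^{9/2}} .
$$

Finally, merge the sites in consecutive groups of four. This respects the middle cut and makes $H$ nearest-neighbour, with local dimension at most $d_0=72^4$. Dividing $H$ by an absolute constant makes all terms have norm at most $1$, and changes $\beta$ only by that constant. This proves Theorem 2. ∎
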